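\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=29mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Sph}{\mathbb S}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Tr}{\mathcal T}
\newcommand{\HH}{\mathcal H}
\newcommand{\DD}{\mathcal D}
\newcommand{\GG}{\mathcal G}
\newcommand{\NN}{\mathcal N}
\newcommand{\EE}{\mathcal E}
\newcommand{\sK}{\mathsf K}
\newcommand{\sP}{\mathsf P}
\newcommand{\cs}{\mathsf c}
\newcommand{\sn}{\mathsf s}
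\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\allowdisplaybreaks[2]
\title[Exponential entropy decay for Boltzmann and BGK]{Exponential Trend to Equilibrium for Boltzmann and BGK Equations under a Single Macroscopic Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the relative entropy of a solution to the cutoff Boltzmann
equation with hard potentials on $\T^3$ decays exponentially, with
computable constants, whenever $\int\av v^\gamma F\,dv$ is bounded in
$(t,x)$. The datum need only have finite energy and entropy. No regularity
and no pointwise upper or lower bound on $F$ is assumed, and the angular
kernel is any nonzero integrable function. The main step is a linear
estimate, over a time window, of the squared Hellinger distance to the
global Maxwellians by the entropy dissipation. For $0\le\gamma\le1$, a
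solution bounded in $L^\infty(\av v^m)$ converges exponentially in that
norm for every $m>5+\gamma$. For BGK, bounded density suffices for
exponential entropy decay. In the Perthame--Pulvirenti class with $m>5$,
uniform integrability of $\rho^{3/2}$ gives exponential convergence in the
weighted norm, and no condition on the solution is needed if it depends on
at most two space variables.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the rate at which large, rough solutions of
\begin{equation}\label{eq:BE}
 \Tr F=Q(F,F),\qquad \Tr:=\partial_t+v\cdot\nabla_x,
\end{equation}
and of the BGK model
\begin{equation}\label{eq:BGK}
 \Tr F=M_F-F
\end{equation}
approach equilibrium. Here $v\in\R^3$ and $x\in\T^3=(\R/2\pi\mathbb Z)^3$,
and the torus has total measure one. The collision operator is
$Q(F,F)=Q^+(F,F)-\nu[F]F$, where
\[
 Q^+(f,g)=\iint Bf'g_*'\,d\sigma dv_*,\qquad
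 \nu[f]=\iint Bf_*\,d\sigma dv_*,\qquad
 v',v_*'=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma.
\]
With $\theta$ the angle between $v-v_*$ and $\sigma\in\Sph^2$, we assume
\begin{equation}\label{eq:kernel}
 B=|v-v_*|^\gamma b(\cos\theta),\qquad 0\le\gamma\le1,\qquad b\ge0,\qquad
 0<\beta_b:=\int_{\Sph^2}b\,d\sigma<\infty .
\end{equation}
Symmetrizing $b$ does not change $Q(F,F)$. We therefore take $b$ even,
which makes $Q^+$ symmetric. In \eqref{eq:BGK}, $M_F$ is the Maxwellian with
the same density $\rho$, mean velocity $U$ and temperature $T$ as
$F(t,x,\cdot)$. We normalize
\begin{equation}\label{eq:cons}
 \iint(1,v,|v|^2)F(t,x,v)\,dvdx=(1,0,3),
\end{equation}
so that the equilibrium is $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$. We write
$\av v=(1+|v|^2)^{1/2}$, $S_\tau f(x,v)=f(x-\tau v,v)$ and
$\norm f_{\infty,m}=\norm{\av v^mf}_{L^\infty}$.

Let $\Phi(r\mid s)=r\log(r/s)-r+s$ and $\Psi(r,s)=(r-s)\log(r/s)$. The
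integrals of $\Phi(f\mid g)$ in $v$ and in $(x,v)$ are denoted by
$H_v(f\mid g)$ and $H(f\mid g)$, and $\HH(t)=H(F(t)\mid\mu)$. The
dissipation is $\DD(t)=\int D_v\,dx$, where
\[
 D_v=\frac14\iiint B\,\Psi(F'F_*',FF_*)\,d\sigma dv_*dv
 \ \text{ for \eqref{eq:BE}},\qquad
 D_v=\int\Psi(F,M_F)\,dv\ \text{ for \eqref{eq:BGK}}.
\]
We shall use the elementary inequalities
\begin{equation}\label{eq:elem}
 (\sqrt r-\sqrt s)^2\le\Phi(r\mid s)
 \le C\Big(1+\log_+\frac rs\Big)(\sqrt r-\sqrt s)^2,\qquad
 4(\sqrt r-\sqrt s)^2\le\Psi(r,s).
\end{equation}

The linear entropy--dissipation inequality conjectured by Cercignani is
false for the kernels \eqref{eq:kernel} \cite{BC99}. Villani \cite{V03}
proved superlinear substitutes, and Mouhot \cite{M06} combined them with
spectral theory to obtain constructive exponential convergence for
homogeneous solutions. In the inhomogeneous case, Desvillettes and Villani
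\cite{DV05} obtained almost exponential decay under uniform smoothness,
decay and positivity assumptions. Gualdani, Mischler and Mouhot \cite{GMM17}
made the rate exponential for smooth hard-sphere solutions. Without cutoff,
smoothness follows from bounds on the local mass, energy and entropy
\cite{IS22}, but the cutoff equation has no such regularization. Carrillo,
Koo and Song \cite{CKS26} recently proved exponential relaxation under
macroscopic bounds for kinetic Fokker--Planck equations.

The two works closest to ours deal with bounded mild solutions. He, Jiang,
Kim, Lee and Park \cite{HJJLP26} assume $\gamma>0$, an angular kernel
bounded above and below, weighted $L^\infty$ data, and a uniform bound on
$\int W(v)\sup_xF\,dv$ for a weight $W\gtrsim\av v^2$. They prove uniqueness
and exponential convergence in a weighted $L^\infty$ norm, with a
nonconstructive prefactor. Lee \cite{Lee26} assumes
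\begin{equation}\label{eq:envelopes}
 a_*e^{-b_*|v|^2}\le F(t,x,v)\le M_0\av v^{-m}
\end{equation}
and controls the entropy over a time window by an observability estimate
for $\log F$, in the spirit of \cite{Tran13}. For $b\ge c_b>0$ and $m>7$,
\cite[Theorem 2.3]{Lee26} gives the constructive bound
\[
 \HH(t)\le C(1+t)^{-r},\qquad
 r^{-1}=\max\{\gamma/3,\,(2-\gamma)/(m-7)\}.
\]
The rate becomes exponential if also $\gamma>0$, $b$ is bounded, and $m$
exceeds a kernel-dependent threshold from \cite{HJJLP26}. For BGK, Lee
obtains exponential entropy decay under \eqref{eq:envelopes} with $m>5$.
Using the large-amplitude theorem of \cite{BKLY26}, he also shows that the
solutions of Perthame and Pulvirenti \cite{PP93} converge exponentially if
$m>10$ and $\rho$ is bounded.

We remove both inequalities in \eqref{eq:envelopes} and the lower bound on
$b$, and we obtain an exponential rate. For hard potentials the only
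remaining hypothesis is a bound on the local moment of order $\gamma$.
Equivalently, the collision frequency satisfies $\nu[F]\le C\av v^\gamma$.
This is weaker than bounded local mass and energy. No perturbative
stability theorem is used.

We keep the time-window strategy of \cite{Lee26}, but apply it to
$g=\sqrt F$, a variable familiar from hydrodynamic limits \cite{GSR09}.
The dissipation shows that $g$ is almost freely transported and that
$g\otimes g$ is almost invariant under collisions. Velocity averaging
\cite{GLPS88} and compactness of the gain term \cite{L94} then force $g$ to
be almost independent of $x$. The triangular structure of the Maxwell
collision operator in the Hermite basis \cite{B88} forces it to be almost
Gaussian. Both steps are linear estimates, valid far from equilibrium, and
they give
\begin{equation}\label{eq:intro-window}
 \int_t^{t+T_1}\inf_{\mathcal M}
 \big\|\sqrt{F(s)}-\sqrt{\mathcal M}\big\|_{L^2_{x,v}}^2\,ds
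 \le C\int_t^{t+T_1}\DD(s)\,ds,
\end{equation}
where $\mathcal M$ ranges over global Maxwellians. The entropy exceeds the
squared distance in \eqref{eq:intro-window} only through large values of
$F$ and large velocities. We bound the first by the dissipation, and the
second by a Povzner-type inequality for $(\sqrt F-\sqrt\mu)_+^2$ whose
source is proportional to $\HH$.

The theorems are stated in Section~\ref{sec:main}, and
\eqref{eq:intro-window} is proved in Section~\ref{sec:transport}.
Sections~\ref{sec:BE} and~\ref{sec:BGK} treat the two equations, and
Section~\ref{sec:PP} the Perthame--Pulvirenti class.
Appendix~\ref{sec:aux} contains three auxiliary collision estimates.

\section{Main results}\label{sec:main}

\begin{definition}
A function $F\ge0$ is an \emph{admissible solution} of \eqref{eq:BE} or
\eqref{eq:BGK} if its gain and loss terms belong to
$L^1_{\rm loc}([0,\infty);L^1_{x,v})$, the equation holds in integral form
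along almost every characteristic, \eqref{eq:cons} holds for all $t$,
$\HH(0)<\infty$, and
\begin{equation}\label{eq:H}
 \HH(t)+\int_s^t\DD(\tau)\,d\tau\le\HH(s),\qquad 0\le s\le t.
\end{equation}
\end{definition}

Throughout, $H_0\ge1$ is an upper bound for $\HH(0)$. All constants below
can be computed from the parameters listed; no proof uses compactness of a
sequence of solutions. Hypotheses that hold only for $t\ge t_*$ are covered
by a translation in time.

\begin{theorem}\label{thm:BE}
Let $F$ be an admissible solution of \eqref{eq:BE} with kernel
\eqref{eq:kernel}, and suppose that
\begin{equation}\label{eq:hyp}
 \int_{\R^3}\av v^\kappa F(t,x,v)\,dv\le\Lambda\qquad\text{for a.e. }(t,x).
\end{equation}
\begin{enumerate}
\item[(a)] Let $\gamma>0$ and $\kappa=\gamma$. There are $T_0,C,\lambda>0$,
depending only on $B,\Lambda,H_0$, such that for all $t\ge0$
\begin{gather}
 \HH(t+T_0)\le\tfrac12\HH(t)+C\int_t^{t+T_0}\DD(s)\,ds,\label{eq:window}\\
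 \HH(t)\le C\,\HH(0)\,e^{-\lambda t}.\label{eq:decay}
\end{gather}
\item[(b)] Let $\gamma=0$, $0<\kappa\le1$, and
$K_0:=\iint\av v^kF(0)\,dvdx<\infty$ for some $k>2$. Then
$\HH(t)\le C(\HH(0)+K_0)e^{-\lambda t}$, where $C,\lambda>0$ depend only on
$B,\Lambda,H_0,\kappa,k$.
\end{enumerate}
\end{theorem}

If \eqref{eq:H} is an equality, \eqref{eq:window} yields
$\HH(t)\le C\int_t^{t+T_0}\DD\,ds$. Thus Cercignani's linear inequality holds
along the flow once the dissipation is integrated over a fixed time. In (b),
some condition beyond finite energy is needed even for homogeneous
solutions \cite{CL03}.

\begin{theorem}\label{thm:BE-weight}
Assume \eqref{eq:kernel} and let $m>5+\gamma$. If $F\ge0$ is a mild solution
of \eqref{eq:BE} satisfying \eqref{eq:cons} and
$\sup_{t\ge0}\norm{F(t)}_{\infty,m}\le M_0$, then
\[
 \HH(t)+\norm{F(t)-\mu}_{\infty,m}\le Ce^{-\lambda t},
\]
where $C,\lambda>0$ depend only on $B,m,M_0$.
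\end{theorem}

This covers every solution in \cite[Theorem 2.3 and Corollary 2.4]{Lee26},
including the range $5+\gamma<m\le7$, where no rate was obtained there.

\begin{theorem}\label{thm:BGK}
Every admissible solution of \eqref{eq:BGK} with $\rho\le\Lambda$ a.e.\
satisfies \eqref{eq:window} and \eqref{eq:decay}, with constants depending
only on $\Lambda$ and $H_0$.
\end{theorem}

\begin{theorem}\label{thm:PP}
Let $m>5$, and let $F$ be an admissible solution of \eqref{eq:BGK} for which
$\norm{F(t)}_{\infty,m}$ is bounded on bounded time intervals. Suppose that
one of the following holds:
\begin{enumerate}
\item[(a)] $F$ does not depend on $x_3$;
\item[(b)] $\sup_{t\ge0}\int_{\{\rho>K\}}\rho^{3/2}\,dx\to0$ as
$K\to\infty$; for instance, $\rho\in L^\infty_tL^p_x$ for some $p>3/2$.
\end{enumerate}
Then $\HH(t)+\norm{F(t)-\mu}_{\infty,m}\le Ce^{-\lambda t}$. The constants
$C,\lambda>0$ depend only on $m$, $\norm{F(0)}_{\infty,m}$ and, in case (b),
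the rate of convergence in $K$.
\end{theorem}

If $\norm{F_0}_{\infty,m}<\infty$ and $\int F_0(x-\tau v,v)\,dv\ge c>0$ for all
$x$ and $\tau\ge0$, then \cite[Theorem 3.1]{PP93} provides a unique solution
with locally bounded weighted norm. It satisfies \eqref{eq:envelopes} on
compact subintervals of $(0,\infty)$, so it is admissible by
\cite[Lemma 6.1]{Lee26} and dominated convergence at $t=0$. By uniqueness it
is independent of $x_3$ if $F_0$ is. Hence (a) is an \emph{unconditional}
result for arbitrarily large data in one or two space dimensions.

\begin{remark}[What is not proved]
The Boltzmann results are conditional: we do not show that \eqref{eq:hyp}
propagates. Nor do we know whether $\kappa=0$, a bound on the density alone,
would suffice there. For BGK in three space dimensions we have not been able
to remove hypothesis (b) of Theorem~\ref{thm:PP}.
\end{remark}

\section{A finite-time transport estimate}\label{sec:transport}

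From now on $\norm\cdot$ and $(\cdot,\cdot)$ refer to $L^2$ in the velocity
variables, and $\norm\cdot_{x,v}$ is the norm of $L^2(\T^3\times\R^3)$. The
functions $\psi_{U,T}=(2\pi T)^{-3/4}e^{-|v-U|^2/(4T)}$ have norm one, and
\begin{equation}\label{eq:overlap}
 (\sqrt\mu,\psi_{U,T})=\Big(\frac{2\sqrt T}{1+T}\Big)^{3/2}
 e^{-|U|^2/(4+4T)}.
\end{equation}
Let $G_1,G_2$ be of the form $a\psi_{U,T}$, with parameters in a compact
subset of $\{a>0,T>0\}$. By \eqref{eq:overlap} and an affine change of
variables, $\norm{G_1-G_2}$ is comparable to the distance between the
parameters. Hence, for each $k$,
\begin{equation}\label{eq:gauss}
 H_v(G_1^2\mid G_2^2)+\norm{\av v^k(G_1-G_2)}^2\le C\norm{G_1-G_2}^2.
\end{equation}

\subsection{The collision average}
The operator
$\sP\phi(v,v_*)=\frac1{4\pi}\int\phi(v',v_*')\,d\sigma$ averages over the
direction of $v-v_*$, with $v+v_*$ and $|v-v_*|$ fixed. It is an orthogonal
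projection in $L^2(\R^6)$, and it fixes $G\otimes G$ for $G=a\psi_{U,T}$.
Given $\psi=\psi_{U,T}$, define $\sK:L^2(\R^3)\to L^2(\R^6)$ by
$\sK f=\sP(f\otimes\psi)$. Then $\norm\sK\le1$ and
\[
 \sK^*(f_1\otimes f_2)(v)=\frac1{4\pi}\iint f_1(v')f_2(v_*')\psi(v_*)\,d\sigma dv_* .
\]
This is symmetric in $f_1,f_2$, and $\sK^*(f\otimes\psi)=\sK^*\sK f$. Let
$V_n$ be the space of Hermite functions of degree $n$ associated with
$\psi$, let $\Pi_N$ be the orthogonal projection onto
$V_0\oplus\dots\oplus V_N$, and let
$\NN=\psi\operatorname{span}\{1,v_1,v_2,v_3,|v|^2\}$.

\begin{lemma}\label{lem:K}
One has $\sK^*(V_n\otimes V_l)\subset V_{n+l}$. The operator $\sK^*\sK$
commutes with every $\Pi_N$, preserves $\NN^\perp$, and is at most $2/5$ on
$\NN^\perp$. For $N\ge1$,
\begin{equation}\label{eq:compact}
 \norm{\sK^*(f_1\otimes f_2)}
 \le\big(\norm{\Pi_Nf_1}+\sqrt{2/N}\,\norm{f_1}\big)\norm{f_2}.
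\end{equation}
\end{lemma}
\begin{proof}
After an affine change of variables, $\psi=\sqrt\mu$. Since
$\psi\psi_*=\psi'\psi_*'$, Bobylev's identity \cite{B88} says that the
Fourier transform of $\psi\,\sK^*(f_1\otimes f_2)$ is
\[
 \frac1{4\pi}\int\widehat{\psi f_1}(\xi^+)\,\widehat{\psi f_2}(\xi^-)\,d\sigma,
 \qquad \xi^\pm=\tfrac12(\xi\pm|\xi|\sigma).
\]
Now $f\in V_n$ exactly when $\widehat{\psi f}=A(\xi)e^{-|\xi|^2/2}$ with $A$ a
homogeneous polynomial of degree $n$. Also $|\xi^+|^2+|\xi^-|^2=|\xi|^2$, and
odd powers of $|\xi|\sigma$ average to zero. This gives the first claim.

Take $f_2=\psi$ and $A=|\xi|^nY_l(\xi/|\xi|)$, where $Y_l$ is a spherical
harmonic and $n-l\in\{0,2,4,\dots\}$. The Funk--Hecke formula shows that
$f_1$ is an eigenfunction of $\sK^*\sK$, with eigenvalue
\[
 \int_0^12s^{n+1}P_l(s)\,ds\le\frac2{n+2},
\]
$P_l$ being the Legendre polynomial. The pairs $(n,l)=(0,0),(1,1),(2,0)$ span
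$\NN$, and $(2,2)$ has eigenvalue $1/4$. This gives the second claim, and
also $\norm{(I-\Pi_N)\sK^*}^2\le2/N$. Finally,
$\sK^*((I-\Pi_N)f_1\otimes f_2)$ lies in the range of $I-\Pi_N$, and
\eqref{eq:compact} follows.
\end{proof}

\subsection{An estimate at fixed time}
For $\delta>0$ put
\[
 \EE_\delta(g)=\norm{\mathbf 1_{|v-v_*|>\delta}(I-\sP)(g\otimes g)}^2 .
\]
We write $\Pi^\mu_N$ for the projection associated with $\sqrt\mu$.

\begin{proposition}\label{prop:static}
There is a family $\GG\ni\sqrt\mu$ of Gaussians $a\psi_{U,T}$, with parameters
in a compact subset of $\{a>0,T>0\}$ determined by $H_0$, and there are
$\delta,N,C$ depending on $H_0,\Lambda$, with the following property. Let
$f(x,v)\ge0$ have total mass one, $H(f\mid\mu)\le H_0$ and
$\int f\,dv\le\Lambda$. Then $g=\sqrt f$ and $h=g-\int g\,dx$ satisfy
\begin{equation}\label{eq:static}
 \min_{G\in\GG}\norm{g-G}_{x,v}^2
 \le C\int\EE_\delta(g)\,dx+C\norm{\Pi_N^\mu h}_{x,v}^2.
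\end{equation}
\end{proposition}
\begin{proof}
We first choose $G$. Put $u=\int g\,dx$ and $\bar f=\int f\,dx$. Jensen's
inequality gives $u^2\le\bar f$, $H_v(\bar f\mid\mu)\le H_0$ and
$(u,\sqrt\mu)\ge\alpha:=e^{-H_0/2}$. The mass of $\bar f$ on
$\{\bar f>L^2\mu\}$ is at most $H_0/(2\log L-1)$, and we fix $L\ge2$ so that
this is at most $\alpha^2/4$. Then
\[
 (u,\psi_{U,T})\le L(\sqrt\mu,\psi_{U,T})+\alpha/2 .
\]
By \eqref{eq:overlap}, the set of $(U,T)$ with
$(\sqrt\mu,\psi_{U,T})\ge\alpha/(2L)$ is compact. Let $\GG$ consist of the
$a\psi_{U,T}$ with $(U,T)$ in this set and $\alpha\le a\le1$. The function
$(u,\psi_{U,T})$ attains its global maximum $a\in[\alpha,1]$ at a point of
this set. Let $\psi$ be a maximizer, $G=a\psi$, and $z=u-G$. Differentiating
in $U$ and $T$ shows that $z\perp\NN$. Below, $\sK$ and $\Pi_N$ are
associated with this $\psi$, and
\[
 \Gamma(g):=\sK^*(g\otimes g)-(g,\psi)g=\int\psi_*\,(\sP-I)(g\otimes g)\,dv_* .
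\]

We claim that
\begin{equation}\label{eq:z}
 \norm z\le100a^{-2}\zeta,\qquad \zeta:=\norm{\Gamma(u)}.
\end{equation}
Expanding $u=a\psi+z$ gives $\Gamma(u)=-a(I-2\sK^*\sK)z+\sK^*(z\otimes z)$.
Since $\Pi_0z=0$, the projection $\Pi_n\sK^*(z\otimes z)$ depends only on
$\Pi_{n-1}z$. Thus Lemma~\ref{lem:K} implies
\[
 \tfrac a5\norm{\Pi_nz}\le\zeta+\norm{\Pi_{n-1}z}^2,\qquad n\ge1.
\]
If $\zeta\le a^2/100$, induction gives $\norm{\Pi_nz}\le10\zeta/a$ for all
$n$. If $\zeta>a^2/100$, we use $\norm z\le1$. This proves \eqref{eq:z}.

Now fix $x$, so that $\norm g\le\sqrt\Lambda$, and split the integral
defining $\Gamma(g)$ at $|v-v_*|=\delta$. In the near part write
$(\sP-I)(g\otimes g)=(\sP-I)(g\otimes g-G\otimes G)$. Cauchy--Schwarz in $v_*$
and the boundedness of $\psi$ give
\[
 \norm{\Gamma(g)}\le\EE_\delta(g)^{1/2}+C\delta^{3/2}\norm{g-G}.
\]
On the other hand,
\[
 \Gamma(g)=\Gamma(u)-ah+\sK^*\big(h\otimes(g+u)\big)-(h,\psi)g .
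\]
By \eqref{eq:compact}, the last two terms have norm at most
$C(\norm{\Pi_Nh}+N^{-1/2}\norm h)$. Because $h$ has zero mean in $x$,
\[
 \norm{\Gamma(u)-ah}_{x,v}^2=\zeta^2+a^2\norm h_{x,v}^2,\qquad
 \norm{g-G}_{x,v}^2=\norm z^2+\norm h_{x,v}^2.
\]
Together with \eqref{eq:z}, these relations yield
\[
 \norm{g-G}_{x,v}^2\le C\int\EE_\delta(g)\,dx+C\norm{\Pi_Nh}_{x,v}^2
 +C(\delta^3+N^{-1})\norm{g-G}_{x,v}^2,
\]
with $C$ independent of $\delta$ and $N$. Fix $\delta$ and $N$ so that the
last term is absorbed. The operator norm of $\Pi_N(I-\Pi^\mu_{N'})$ tends to
zero as $N'\to\infty$, uniformly over the compact set of $(U,T)$. A second
absorption therefore replaces $\Pi_N$ by $\Pi^\mu_{N'}$.
\end{proof}

\subsection{The time window}
Let $F$ be an admissible solution of either equation with
$\int\av v^\gamma F\,dv\le\Lambda$, where $\gamma=0$ for BGK. Put
\[
 g=\sqrt F,\qquad X(t)=\min_{G\in\GG}\norm{g(t)-G}_{x,v}.
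\]

\begin{lemma}\label{lem:diss}
One has $\EE_\delta(g)\le C_\delta D_v$. If $s,t$ belong to an interval $I$ of
length $L$, then
\begin{equation}\label{eq:free}
 \norm{\av v^{-1/2}(g(t)-S_{t-s}g(s))}_{x,v}^2\le C(1+L)\int_I\DD\,d\tau .
\end{equation}
\end{lemma}
\begin{proof}
Let $d=\iint B(g'g_*'-gg_*)^2\,d\sigma dv_*$ for Boltzmann, and
$d=(\sqrt{M_F}-g)^2$ for BGK. By \eqref{eq:elem}, $\int d\,dv\le D_v$.

For BGK,
$\EE_\delta(g)\le\norm{g\otimes g-\sqrt{M_F}\otimes\sqrt{M_F}}^2\le4\rho\int d\,dv$.
For Boltzmann, consider the form
$\iint b(\omega\cdot\sigma)(\phi(\omega)-\phi(\sigma))^2\,d\omega d\sigma$ on
$L^2(\Sph^2)$. On harmonics of degree $l$ its eigenvalue is
$2\int b\,(1-P_l(\cos\theta))\,d\sigma$. This is positive for $l\ge1$ and tends
to $2\beta_b$, so the form has a spectral gap. Applying the gap to
$g\otimes g$ on each collision sphere gives
$\EE_\delta(g)\le C\delta^{-\gamma}\int d\,dv$.

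Next, $|v-v_*|\le\av v\av{v_*}$ implies
$\nu[F]\le\beta_b\Lambda\av v^\gamma$. The identity
$r^2-s^2=2s(r-s)+(r-s)^2$ and Cauchy--Schwarz give, for both equations,
\[
 |\Tr F|\le C\sqrt{\av vFd}+d .
\]
Fix a characteristic and let $A$ be the integral of $d$ along it over $I$. If
$A=0$, then $F$ is constant on it. Otherwise
$|\Tr\sqrt{F+A}|\le C\sqrt{\av vd}+d/(2\sqrt A)$. In both cases the oscillation
of $\sqrt F$ over $I$ is at most $C\sqrt{(1+L)\av vA}$. Squaring and integrating
over all characteristics proves \eqref{eq:free}.
\end{proof}

\begin{proposition}\label{prop:window}
There are $T_1,C$, depending only on $B,\Lambda,H_0$, such that
\begin{equation}\label{eq:X}
 \int_IX^2\,dt\le C\int_I\DD\,dt
\end{equation}
for every interval $I\subset[0,\infty)$ of length at least $T_1$.
\end{proposition}
\begin{proof}
Let $h_0(x,v)$ have zero mean in $x$, with Fourier coefficients $h_j(v)$. For
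a Schwartz function $\phi$ and $j\in\mathbb Z^3\setminus\{0\}$, Plancherel's
theorem in $\tau$ and Cauchy--Schwarz on the planes orthogonal to $j$ give
\[
 \int_\R\Big|\int\phi\,h_je^{-i\tau j\cdot v}\,dv\Big|^2d\tau
 =\frac{2\pi}{|j|}\int_\R\Big|\int_{v\cdot j=s|j|}\phi\,h_j\Big|^2ds
 \le C_\phi\norm{h_j}^2 .
\]
Hence $\int_\R\norm{\Pi^\mu_NS_\tau h_0}_{x,v}^2\,d\tau\le C\norm{h_0}_{x,v}^2$.

Let $|I|=L$ and $h=g-\int g\,dx$, so that $\norm{h(s)}_{x,v}\le X(s)$. Subtracting
the spatial mean is a contraction that commutes with $S_\tau$, and Hermite
functions decay rapidly. Thus \eqref{eq:free} yields, for every $s\in I$,
\[
 \int_I\norm{\Pi_N^\mu h(t)}_{x,v}^2\,dt\le CX(s)^2+CL(1+L)\int_I\DD\,dt.
\]
Average over $s$ and use \eqref{eq:static} and Lemma~\ref{lem:diss}:
\[
 \int_IX^2\,dt\le\frac CL\int_IX^2\,dt+C(1+L)^2\int_I\DD\,dt.
\]
The choice $L=T_1:=2C$ proves \eqref{eq:X} for intervals of that length. A
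longer interval is covered by such subintervals, each point being used at
most twice.
\end{proof}

\section{The Boltzmann equation}\label{sec:BE}

Until Section~\ref{sec:weighted}, $F$ satisfies the hypotheses of
Theorem~\ref{thm:BE}, and we set $k=3$ if $\gamma>0$. Write
$\cs=\cos(\theta/2)$, $\sn=\sin(\theta/2)$ and
$b_\eps=b\mathbf 1_{\cs,\sn\ge\eps}$. Lemma~\ref{lem:change} implies, for every
$v$ and every $\phi\ge0$,
\begin{equation}\label{eq:marginal}
 \iint b_\eps\,(\phi'+\phi_*')\,d\sigma dv_*\le2\eps^{-3}\beta_b\int\phi\,dv.
\end{equation}
Fix $\eps_b>0$ with $\int b_{\eps_b}\,d\sigma\ge\beta_b/2$. The velocity tails are
measured by
\[
 Y_s(t)=\iint\av v^s\big(\sqrt F-\sqrt\mu\big)_+^2\,dvdx .
\]
By \eqref{eq:elem}, $Y_0\le\norm{g-\sqrt\mu}_{x,v}^2\le\HH$.

\subsection{Positivity and large values}
The first lemma is a partial substitute for the Gaussian lower bounds of
\cite{M05,HJJLP26}.

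\begin{lemma}\label{lem:lower}
There are $\eps_0,c_0>0$ such that, if $t\ge1$ and
$\int_{t-1}^tX^2\,ds\le\eps_0$, then
\begin{equation}\label{eq:lower}
 \big|\{v:|v|\le1,\ F(t,x,v)\ge c_0\}\big|\ge1\qquad\text{for a.e. }x.
\end{equation}
\end{lemma}
We call such times \emph{good}.
\begin{proof}
Let $\xi(s,y)=\min_{G\in\GG}\norm{g(s,y)-G}^2$, so that
$\int\xi\,dy\le X(s)^2$. All $G\in\GG$ satisfy $G\ge2c_1>0$ on $\{|v|\le3\}$.
Hence the set $Z=\{|v|\le3,\ g(s,y,v)<c_1\}$ has measure at most $\xi/c_1^2$.
If $|v|\le1$ and $1\le|v-v_*|\le2$, then $|v'|,|v_*'|\le3$. By
\eqref{eq:marginal},
\[
 Q^+(F,F)(s,y,v)\ge c_1^4\iint_{1\le|v-v_*|\le2}b_{\eps_b}
 \big(1-\mathbf 1_Z(v')-\mathbf 1_Z(v_*')\big)\,d\sigma dv_*\ge c_2-C\xi(s,y).
\]
As $\nu[F]\le2\beta_b\Lambda$ for $|v|\le1$, Duhamel's formula gives
\[
 F(t,x,v)\ge e^{-2\beta_b\Lambda}\Big(\frac{c_2}2-C\int_{1/2}^1\xi(t-\tau,x-\tau v)\,d\tau\Big).
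\]
By the substitution $y=x-\tau v$, the last integral has integral at most
$C\eps_0$ over $\{|v|\le1\}$. For small $\eps_0$, Chebyshev's inequality
proves \eqref{eq:lower}.
\end{proof}

\begin{lemma}\label{lem:upgrade}
For every $\eta>0$ there is $C_\eta$ such that, at good times,
\begin{equation}\label{eq:upgrade}
 \HH\le C_\eta(X^2+\DD)+\eta Y_k.
\end{equation}
\end{lemma}
\begin{proof}
We first show that there is $K\ge1$ for which
\begin{equation}\label{eq:large}
 \int F\log_+(F/K)\,dv\le CD_v .
\end{equation}
Fix $x$ and $v$. By \eqref{eq:lower}, the set of $v_*$ with $F_*\ge c_0$ and
$|v-v_*|\ge1/3$ has measure at least $1/2$. Its product with $\Sph^2$ has
measure at least $\beta_b/4$ for $b_{\eps_b}\,d\sigma dv_*$. By
\eqref{eq:marginal}, the set where $\max\{F',F_*'\}>L$ has measure at most
$2\eps_b^{-3}\beta_b\Lambda/L$, and we fix $L\ge1$ so that this is at most
$\beta_b/8$. On what remains, $FF_*\ge c_0F$ and $F'F_*'\le L^2$. If
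$F(v)\ge K:=\max\{1,2L^2/c_0\}$, it follows that
$\Psi(F'F_*',FF_*)\ge\frac12c_0F\log(F/K)$ there. Integration gives
\eqref{eq:large}.

Let $G\in\GG$ attain $X$. By \eqref{eq:cons},
\begin{equation}\label{eq:best}
 H(F\mid G^2)=\HH+H(\mu\mid G^2)\ge\HH .
\end{equation}
The quantity $\log_+(F/G^2)$ is at most $C\av v^2+\log_+(F/K)$. It vanishes
unless $g>G$, and then $(g-G)^2\le F$. So \eqref{eq:elem} gives
\[
 \Phi(F\mid G^2)\le C(g-G)^2+C\av v^2(g-G)_+^2+CF\log_+(F/K).
\]
For $R\ge1$ we use $\av v^2\le R^2+R^{2-k}\av v^k$ and
$(g-G)_+\le(g-\sqrt\mu)_++|\sqrt\mu-G|$. By \eqref{eq:gauss},
\[
 \norm{\av v^{k/2}(\sqrt\mu-G)}^2\le C\norm{\sqrt\mu-G}^2\le C(X^2+\HH).
\]
Altogether $\HH\le C(R^2X^2+\DD)+CR^{2-k}(Y_k+\HH)$. Take $R$ large.
\end{proof}

\subsection{Velocity tails}
\begin{lemma}\label{lem:tail}
Suppose that $\iint\av v^{k+\gamma}F\,dvdx$ is locally integrable on a time
interval $J$. Then $Y_k$ is locally absolutely continuous on $J$. Almost
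everywhere on $J$, $Y_k'\le Y_{k+\gamma}+C\HH$, and
\begin{equation}\label{eq:tail}
 Y_k'\le-cY_{k+\gamma}+C\HH\qquad\text{at good times}.
\end{equation}
\end{lemma}
\begin{proof}
Put $w=\av v^k$, $\psi=\sqrt\mu$, $p=(g-\psi)_+$, $f=p^2$, $F_1=F-f$ and
$y_s=\int\av v^sf\,dv$. Along characteristics $\Tr f=\chi Q(F,F)$, where
$\chi=(1-\psi/g)_+$. By \eqref{eq:hyp}, both $wQ^+(F,F)$ and $w\nu[F]F$ belong to
$L^1_{\rm loc}(J;L^1_{x,v})$. Thus $Y_k$ is locally absolutely continuous, with
$Y_k'=\iint w\,\Tr f\,dvdx$. One checks that
\[
 0\le\chi\le\min\{1,p/\psi\},\qquad \chi F=f+\psi p,\qquad
 0\le F_1\le\psi(\psi+2p).
\]
Using $\psi'\psi_*'=\psi\psi_*$ and the evenness of $b$, we obtain
$\Tr f\le A_1+A_2+A_3$, where
\begin{align*}
 A_1&=Q^+(f,f)+2Q^+(f,F_1)-\nu[F]f,\\
 A_2&=\psi p\,(\nu[\mu]-\nu[F]),\\
 A_3&=4p\iint B\,\psi_*\,p'\,(\psi+p)_*'\,d\sigma dv_* .
\end{align*}
We estimate $\int wA_i\,dv$ at a fixed point $(t,x)$.

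With $\Delta w$ as in Lemma~\ref{lem:povzner},
\[
 \int wA_1\,dv=\iint f\big(\tfrac12f_*+F_{1*}\big)\Delta w\,dv_*dv
 +\beta_b\iint|v-v_*|^\gamma fF_{1*}w_*\,dv_*dv.
\]
All velocity moments of $F_1$ are bounded, since $\norm p^2\le\Lambda$. Also
$\min\{\av v,\av{v_*}\}^{k+\gamma}\le\av v^{k+\gamma-\kappa}\av{v_*}^\kappa$.
Hence Lemma~\ref{lem:povzner} and \eqref{eq:hyp} give
\[
 \int wA_1\,dv\le-c\rho\,y_{k+\gamma}+Cy_{k+\gamma-\kappa}+Cy_\gamma.
\]

Next, $\mu-F\le2\psi|g-\psi|$ implies
$\nu[\mu]-\nu[F]\le C\av v^\gamma\norm{g-\psi}$. Therefore
$\int wA_2\,dv\le C\norm{g-\psi}^2$.

For $A_3$, put $s=k+\gamma$, $P=\av v^{s/2}p$ and $W=p+\av v^{s/2}\psi$. Then
$\norm P^2=y_s$ and $\norm W\le C$. Since
$\av v^2\le\av{v'}^2+\av{v_*'}^2$,
\[
 \av v^{s/2}p'(\psi+p)_*'\le C(P'W_*'+W'P_*').
\]
Moreover $w|v-v_*|^\gamma\psi_*\le C\av v^s\psi_{0,2}(v_*)$. Thus
\[
 \int wA_3\,dv\le C\iiint b\,\psi_{0,2}(v_*)\,P\,P'\,W_*'\,d\sigma dv_*dv.
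\]
Write $b\le L+(b-L)_+$. By Cauchy--Schwarz and the pre/post-collisional
change of variables, the second part contributes at most
$C\norm{(b-L)_+}_{L^1(\Sph^2)}\,y_s$. The first part contributes
$CL\,(P,\sK^*(P\otimes W))$, with $\sK$ associated with $\psi_{0,2}$. We apply
\eqref{eq:compact}, and note that $\norm{\Pi_NP}\le C_N\norm p$ because Hermite
functions decay rapidly. Choosing first $L$ and then $N$ large, we get
$\int wA_3\,dv\le\eta y_s+C_\eta y_0$ for any $\eta>0$.

Since $\kappa>0$, the moments $y_{k+\gamma-\kappa}$ and $y_\gamma$ are also at most
$\eta y_{k+\gamma}+C_\eta y_0$. As $y_0\le\norm{g-\psi}^2$, we conclude that for
every $\eta>0$
\[
 \int w\,\Tr f\,dv\le(\eta-c\rho)\,y_{k+\gamma}+C_\eta\norm{g-\sqrt\mu}^2 .
\]
Integrate in $x$. At good times $\rho\ge c_0$ by \eqref{eq:lower}, and both
inequalities follow.
\end{proof}

\subsection{Entropy decay}
\begin{proof}[Proof of Theorem~\ref{thm:BE}]
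(a) Let $T_0=\max\{T_1,3\}$ and $I=[t,t+T_0]$. We may assume $\HH(t)>0$. If
$\int_IX^2>\eps_0$, then \eqref{eq:X} gives $\int_I\DD\ge c$, and
\eqref{eq:window} follows from $\HH\le H_0$.

Otherwise every time in $J=(t+1,t+3)$ is good. By Lemma~\ref{lem:moments}, all
moments of $F$ are locally integrable on $J$, so Lemma~\ref{lem:tail}
applies. On $J$ we have $Y_0\le\HH\le\HH(t)$, and H\"older's inequality gives
$Y_{3+\gamma}\ge Y_3^{1+\gamma/3}\HH(t)^{-\gamma/3}$. Hence $y=Y_3/\HH(t)$
satisfies
\[
 y'\le-cy^{1+\gamma/3}+C\qquad\text{on }J.
\]
This forces $y\le C$ on $(t+2,t+3)$, whatever the behavior of $y$ near $t+1$.
Integrate \eqref{eq:upgrade} over $(t+2,t+3)$, and use \eqref{eq:X} and the
monotonicity of $\HH$:
\[
 \HH(t+T_0)\le C_\eta\int_I\DD\,ds+C\eta\,\HH(t).
\]
For small $\eta$ this is \eqref{eq:window}. Combining \eqref{eq:window} with
\eqref{eq:H} gives
\[
 \HH(t+T_0)\le\frac{C+1/2}{C+1}\,\HH(t),
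\]
and iteration proves \eqref{eq:decay}.

(b) By Lemma~\ref{lem:moments}, Lemma~\ref{lem:tail} applies on $[0,\infty)$.
By \eqref{eq:X} and \eqref{eq:H},
\[
 Z(t):=\int_t^\infty(X^2+\DD)\,ds\le C\HH(t).
\]
In particular, the set $\mathcal B$ of times that are not good has measure at
most $1+CH_0/\eps_0$. Outside $\mathcal B$, \eqref{eq:tail} and
\eqref{eq:upgrade} with small $\eta$ give
\[
 Y_k'+c_1(Y_k+\HH)\le C_1(X^2+\DD).
\]
On $\mathcal B$ we have $Y_k'\le Y_k+C\HH$. The function
$\mathcal L=Y_k+C_1Z+\HH$ is comparable to $Y_k+\HH$, and $\HH$ is
nonincreasing. Therefore
$\mathcal L'\le(-\lambda+C\mathbf 1_{\mathcal B})\mathcal L$ in the sense of
measures, and
$\mathcal L(t)\le e^{C|\mathcal B|-\lambda t}\mathcal L(0)$. It remains to note
that $Y_k(0)\le K_0$.
\end{proof}

\subsection{Decay in the weighted norm}\label{sec:weighted}
The passage from an integral norm to a supremum norm follows the scheme of
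\cite{G10}. For hard spheres, the gain-to-loss ratio found below also appears
in the linear theory of \cite{GMM17}.

\begin{proof}[Proof of Theorem~\ref{thm:BE-weight}]
We first check \eqref{eq:H}. Let $F_\eps=F+\eps\mu$, so that
$|\log F_\eps|\le C(|\log\eps|+\av v^2)$. Since $m>5+\gamma$, the chain rule and
symmetrization give
\[
 \frac d{dt}H(F_\eps\mid\mu)=-\frac14\int B\,(F'F_*'-FF_*)
 \log\frac{F_\eps'F_{\eps*}'}{F_\eps F_{\eps*}} ,
\]
the integral being over $(x,v,v_*,\sigma)$. Replacing $F$ by $F_\eps$ in the
first factor costs $O(\eps|\log\eps|)$, and Fatou's lemma gives \eqref{eq:H}.
Thus Theorem~\ref{thm:BE} applies; for $\gamma=0$ take $\kappa=1$ and
$2<k<m-3$. With $h=F-\mu$, Pinsker's inequality gives
$\norm{h(t)}_{L^1_{x,v}}\le Ce^{-\lambda_1t}$.

Put $N(t)=\norm{h(t)}_{\infty,m}\le C$ and $r(t,x)=\int|h|\,dv\le CN(t)$. The
function $\nu=\nu[\mu]$ satisfies $\nu\ge\nu_0>0$, and
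$\nu/\av v^\gamma\to\beta_b$ as $|v|\to\infty$. The equation reads
\[
 \Tr h+\nu h=\mathcal S:=Q^+(h,F+\mu)-F\nu[h].
\]
Splitting the integral at large $|v_*|$ gives
$|\nu[h]|\le\av v^\gamma(\eta N+C_\eta r)$ for any $\eta>0$.

For any $R,\eta>0$ we claim that
\begin{equation}\label{eq:S1}
 |\mathcal S|\le\eta N+C_{R,\eta}\,r\qquad\text{for }|v|\le R.
\end{equation}
Indeed, $|h'|(F+\mu)_*'\le CN\av{v_*}^{-m}$. So the part of $Q^+$ where
$|v_*|>L$ or $\min\{\cs,\sn\}<\eps$ is at most $\eta N$ for large $L$ and small
$\eps$. The rest is at most $Cr$ by \eqref{eq:marginal}.

Now let $\eps$ be small and $|v|\ge1/\eps$. If $|v_*'|\le\eps|v|$, then
\[
 |v-v_*|=|v-v_*'|/\cs\le(1+\eps)|v|/\cs,\qquad
 |v'|\ge|v-v_*|-|v_*'|\ge(1-2\eps)|v|/\cs .
\]
By Lemma~\ref{lem:change}, this region contributes to $Q^+(|h|,F+\mu)$ at most
\[
 (1+C\eps)\,\omega\,N\av v^{\gamma-m}\int(F+\mu)\,dv,\qquad
 \omega:=\int b\,\cs^{\,m-3-\gamma}\,d\sigma,
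\]
and $\int(F+\mu)\,dv\le2+r$. Symmetrically, the region $|v'|\le\eps|v|$
contributes at most $Cr\av v^{\gamma-m}$. In the remaining region,
$\av{v'}\av{v_*'}\ge c\eps|v|(|v|+|v_*|)$, so its contribution is at most
$C_\eps N|v|^{3+\gamma-2m}$. Because $b$ is even and $m-3-\gamma>2$,
\[
 2\omega=\int b\,(\cs^{\,m-3-\gamma}+\sn^{\,m-3-\gamma})\,d\sigma<\beta_b.
\]
Fix $\vartheta\in(2\omega/\beta_b,1)$. Taking $\eps$ small and $|v|$ large, and
using \eqref{eq:S1} for the other velocities, we obtain
\begin{equation}\label{eq:S2}
 \av v^m|\mathcal S|\le\nu(v)\,(\vartheta N+Cr)\qquad\text{for all }v.
\end{equation}

Fix $0<\lambda\le\lambda_1$ with $\lambda<(1-\vartheta)\nu_0$. Let $N^*$ and $r^*$ be
the essential suprema of $e^{\lambda t}N$ and $e^{\lambda t}r$ over a bounded
time interval $[0,t_2]$. Duhamel's formula and \eqref{eq:S2} give
$N^*\le N(0)+\frac{\nu_0}{\nu_0-\lambda}(\vartheta N^*+Cr^*)$, and hence
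\begin{equation}\label{eq:Nstar}
 N^*\le C(1+r^*).
\end{equation}
Duhamel's formula and \eqref{eq:S1} give
\begin{multline*}
 r(t,x)\le CR^{3-m}N(t)+Ce^{-\nu_0t}\\
 +\int_0^te^{-\nu_0\tau}\int_{|v|\le R}
 \big(\eta N(t-\tau)+C_{R,\eta}\,r(t-\tau,x-\tau v)\big)\,dvd\tau .
\end{multline*}
For $\tau\le\delta$ we use $r\le CN$. For $\tau\ge\delta$, the substitution
$y=x-\tau v$ bounds the integral of $r$ by
$C_{R,\delta}\norm{h(t-\tau)}_{L^1_{x,v}}$. Choosing $R$, $\eta$ and $\delta$ in this
order, we get $r^*\le\eta'N^*+C_{\eta'}$ for any $\eta'>0$. With
\eqref{eq:Nstar}, this bounds $N^*$ independently of $t_2$.
\end{proof}

\section{The BGK equation: exponential entropy decay}\label{sec:BGK}

Here $F$ is an admissible solution of \eqref{eq:BGK}. For $t\ge t_1$,
\begin{equation}\label{eq:duhamel}
 F(t)=e^{-(t-t_1)}S_{t-t_1}F(t_1)+\int_0^{t-t_1}e^{-\tau}S_\tau M_F(t-\tau)\,d\tau .
\end{equation}
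We also recall that $\HH=H(F\mid M_F)+H(M_F\mid\mu)$ and $H(F\mid M_F)\le\DD$.

The next two lemmas adapt estimates from \cite[Section 7]{Lee26}. The density
bound used there turns out to be unnecessary for them.

\begin{lemma}\label{lem:pressure}
There is $b_0>0$, depending only on $H_0$, with the following property. Let
$t\ge2$, and let $f(v)$ have finite energy and satisfy
$f\ge\int_1^2e^{-\tau}M_F(t-\tau,x-\tau v,v)\,d\tau$. Then
\begin{equation}\label{eq:pressure}
 \rho_f\ge b_0,\qquad \rho_fT_f\ge b_0(1+|U_f|^2).
\end{equation}
In particular this holds for $f=F(t,x,\cdot)$.
\end{lemma}
\begin{proof}
At time $s$, let $E_s$ be the set where $\rho\ge1/2$ and
$H_v(M_F\mid\mu)\le4H_0\rho$. Then
$\int_{E_s}\rho\,dx\ge1-\frac12-\frac14$. Since
\[
 H_v(M_F\mid\mu)=\rho\log\rho-\rho+1+\frac\rho2\big(|U|^2+3(T-1-\log T)\big),
\]
the parameters $(\rho,U,T)$ stay in a compact subset of $\{\rho>0,T>0\}$ on
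$E_s$. Hence $|E_s|\ge c$, and $M_F\ge c$ on $E_s\times\{|v|\le R_0\}$, where
$R_0=\pi\sqrt3$. It follows that
\[
 f\ge f_0:=c\,\mathbf 1_{|v|\le R_0}\int_1^2\mathbf 1_{E_{t-\tau}}(x-\tau v)\,d\tau.
\]
For $\tau\in[1,2]$, the points $x-\tau v$ with $|v|\le R_0$ cover the torus, so
$\int f_0\,dv\ge c$. As $f_0$ is also bounded and supported in a fixed ball,
$\int|v-a|^2f_0\,dv\ge c(1+|a|^2)$ for all $a\in\R^3$. Take $a=U_f$.
\end{proof}

\begin{lemma}\label{lem:lattice}
Let $M(y,\cdot)$ be Maxwellians whose parameters $(\rho,U,T)$ depend only on
$y_1,\dots,y_d$. For $\tau\ge\delta>0$ and $j\in\{0,1\}$,
\[
 \int\av v^{2j}M(x-\tau v,v)\,dv
 \le C_\delta\int\rho\,(1+T^{-d/2})(1+|U|^2+T)^j\,dy.
\]
\end{lemma}
\begin{proof}
Let $j=0$. Integrate out $v_{d+1},\dots,v_3$ and substitute $y=x-\tau v$ in the
other variables. The result is the integral of $\rho(y)$ against a periodized
$d$-dimensional Gaussian of variance $\tau^2T(y)$, which is at most
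$C(1+(\tau^2T)^{-d/2})$. For $j=1$, bound $\av v^2M$ by $C(1+|U|^2+T)$ times the
Maxwellian with parameters $(\rho,U,2T)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:BGK}]
Fix $t_0\ge0$ and put $t_1=t_0+2$. After time $t_1$, Lemma~\ref{lem:pressure}
gives $b_0\le\rho\le\Lambda$ and $T\ge b_0/\Lambda$. Let $e_2=\int|v|^2F\,dv$ and
$0<\delta<1$. By Lemma~\ref{lem:lattice} and \eqref{eq:cons}, the delays
$\tau\ge\delta$ in \eqref{eq:duhamel} contribute at most $C_\delta$ to $e_2(t,x)$.
For the other terms we use
\[
 \int|v|^2f\,dv\le4H_v(f\mid\mu)+C,
\]
which follows from $f\phi\le\Phi(f\mid\mu)+\mu(e^\phi-1)$ with $\phi=|v|^2/4$.
Transport preserves $H(\cdot\mid\mu)$, and
$H(M_F\mid\mu)\le\HH\le\HH(t_0)$. So there is $K_\delta\ge1$ such that
\begin{equation}\label{eq:energy}
 \int(e_2(t,x)-K_\delta)_+\,dx\le4\big(\delta+e^{-(t-t_1)}\big)\HH(t_0),
 \qquad t\ge t_1.
\end{equation}

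Let $G\in\GG$ attain $X(t)$. By \eqref{eq:best},
$\HH\le H(F\mid M_F)+H(M_F\mid G^2)$. Where $e_2\le2K_\delta$, the parameters of
$M_F$ lie in a compact set, and \eqref{eq:gauss} gives
\[
 H_v(M_F\mid G^2)\le C_\delta\norm{\sqrt{M_F}-G}^2\le C_\delta\big(D_v+\norm{g-G}^2\big).
\]
Where $e_2>2K_\delta$, we use $M_F\le C$ to get
$H_v(M_F\mid G^2)\le C(1+e_2)\le C(e_2-K_\delta)_+$, with $C$ independent of
$\delta$. Consequently
\[
 \HH(t)\le C_\delta(X^2+\DD)(t)+C\big(\delta+e^{-(t-t_1)}\big)\HH(t_0).
\]
Choose $\delta$ small and $T_0\ge\max\{T_1,3\}$ large, and integrate over the last
unit of time in $[t_0,t_0+T_0]$. Proposition~\ref{prop:window} gives
\eqref{eq:window}, and \eqref{eq:decay} follows as before.
\end{proof}

\section{Application to the Perthame--Pulvirenti class}\label{sec:PP}

We use the estimate of \cite[Section 2]{PP93}: for $f(v)\ge0$ with finite
energy, and for $j=0$ or $j>5$,
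\begin{equation}\label{eq:PP}
 \norm{M_f}_{\infty,j}\le C_j\norm f_{\infty,j}.
\end{equation}
Since $f_1+f_2$ and $f_1+M_{f_2}$ have the same mass, momentum and energy,
\begin{equation}\label{eq:sum}
 \norm{M_{f_1+f_2}}_{\infty,j}\le C_j\big(\norm{f_1}_{\infty,j}+\norm{M_{f_2}}_{\infty,j}\big).
\end{equation}
This device, and the splitting into recent and old parts below, are taken
from \cite{Lee26}. The new ingredient is the unweighted bound, which comes
first.

\begin{proof}[Proof of Theorem~\ref{thm:PP}]
Let $d=2$ in case (a) and $d=3$ in case (b), and put
\[
 \varpi(K)=\sup_{t\ge0}\int_{\{\rho>K\}}\rho^{d/2}\,dx .
\]
In case (a), $\varpi(K)\le H_0/(\log K-1)$ for $K>e$. So $\varpi(K)\to0$ in both
cases. Let $n_j(t)=\sup_{s\le t}\norm{F(s)}_{\infty,j}$. By \eqref{eq:PP} and
Gr\"onwall's lemma, $n_m(4)\le Cn_m(0)$.

Let $t\ge4$ and $0<\delta<1$. In \eqref{eq:duhamel} with $t_1=2$, let
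$F^{\rm r}$ be the contribution of the delays $\tau\le\delta$, and
$F^{\rm o}=F-F^{\rm r}$. By \eqref{eq:PP} and \eqref{eq:sum}, for $j\in\{0,m\}$,
\begin{equation}\label{eq:split}
 \norm{M_F(t)}_{\infty,j}\le C\delta\,n_j(t)+C\norm{M_{F^{\rm o}}(t)}_{\infty,j}.
\end{equation}
We fix $\delta$ so that $C\delta\le1/4$. The parameters
$(\rho^{\rm o},U^{\rm o},T^{\rm o})$ of $F^{\rm o}$ satisfy \eqref{eq:pressure}. In
particular
\begin{equation}\label{eq:old}
 \norm{M_{F^{\rm o}}}_{\infty,0}\le C\sup_x\rho^{\rm o}(T^{\rm o})^{-3/2}
 \le C\sup_x(\rho^{\rm o})^{5/2}.
\end{equation}

At times $s\in[2,t]$ we have $\rho T\ge b_0$ by \eqref{eq:pressure} and
$\rho T^{-3/2}\le Cn_0(t)$ by \eqref{eq:PP}. Hence
\begin{equation}\label{eq:temp}
 T^{-1}\le C\min\{\rho,\ n_0(t)^{2/5}\}.
\end{equation}
Thus $\rho T^{-d/2}\le C_K$ where $\rho\le K$, and
$\rho T^{-d/2}\le C\rho^{d/2}n_0(t)^{2/5}$ everywhere. Lemma~\ref{lem:lattice}
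with $j=0$ gives
\[
 \rho^{\rm o}(t,x)\le Cn_m(2)+C_K+C\varpi(K)\,n_0(t)^{2/5}.
\]
Inserting this in \eqref{eq:old} and \eqref{eq:split}, we find
\[
 \norm{M_F(t)}_{\infty,0}\le\big(\tfrac14+C\varpi(K)^{5/2}\big)n_0(t)+C_K .
\]
Fix $K$ so that the bracket is at most $1/2$. Then \eqref{eq:duhamel} with
$t_1=4$ gives $n_0(t)\le n_0(4)+\frac12n_0(t)+C$. So $n_0$ is bounded, and by
\eqref{eq:temp} the temperature is bounded below for $t\ge2$.

Now Lemma~\ref{lem:lattice} with $j=1$ and \eqref{eq:cons} give
$\int\av v^2F^{\rm o}\,dv\le C$. Together with \eqref{eq:pressure}, this places
the parameters of $M_{F^{\rm o}}$ in a compact set, so
$\norm{M_{F^{\rm o}}}_{\infty,m}\le C$. By \eqref{eq:split} and \eqref{eq:duhamel},
$n_m$ is bounded too. In particular $\rho$ is bounded, and
Theorem~\ref{thm:BGK} gives exponential decay of $\HH$.

Finally put $r(t,x)=\int\av v^2|F-\mu|\,dv$. Pinsker's inequality and
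interpolation with the bound on $n_m$ give $\int r\,dx\le Ce^{-\lambda t}$ for
some $\lambda\in(0,1/2]$. For $t\ge2$ the parameters of $M_F$ lie in a compact
set and are Lipschitz functions of the moments of $F$. Therefore
\begin{equation}\label{eq:lip}
 |M_F-\mu|\le C\,r(t,x)\,e^{-2c|v|^2}.
\end{equation}
From $(\Tr+1)(F-\mu)=M_F-\mu$ we obtain
\[
 r(t,x)\le Ce^{-t}+C\int_0^{t-2}e^{-\tau}\int e^{-c|v|^2}r(t-\tau,x-\tau v)\,dvd\tau .
\]
For $\tau\ge\delta'$ the inner integral is at most
$C_{\delta'}\int r(t-\tau,y)\,dy$, by Lemma~\ref{lem:lattice}. Thus the supremum
$r^*$ of $e^{\lambda t}r$ over any interval $[2,t_2]$ satisfies
$r^*\le C\delta'r^*+C_{\delta'}$. For small $\delta'$ we get
$r\le Ce^{-\lambda t}$. Then \eqref{eq:lip} and \eqref{eq:duhamel} give
$\norm{F(t)-\mu}_{\infty,m}\le Ce^{-\lambda t}$.
\end{proof}

\appendix
\section{Auxiliary collision estimates}\label{sec:aux}

The first lemma is the change of variables behind the cancellation lemma of
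\cite{ADVW00}. The other two are versions of Povzner's inequality and of the
generation of moments in \cite{MW99}.

\begin{lemma}\label{lem:change}
For every $v$ and all nonnegative $\beta(\theta)$ and $\phi$,
\[
 \iint\beta(\theta)\phi(v_*')\,d\sigma dv_*
 =\int_{\Sph^2}\frac{\beta(\theta)}{\cs^3}\,d\sigma\int\phi\,dv.
\]
The same identity holds with $v'$ and $\sn$ in place of $v_*'$ and $\cs$.
\end{lemma}
\begin{proof}
Write $v_*=v-r\omega$ with $|\omega|=1$. Then $v_*'=v-r\cs\,n$, where $n$ is the
unit bisector of $\omega$ and $\sigma$. By rotation invariance, $n$ is uniformly
distributed on $\Sph^2$ for each fixed $\theta$. Substitute $r'=r\cs$. The
second identity follows by changing $\sigma$ into $-\sigma$.
\end{proof}

\begin{lemma}\label{lem:povzner}
For $k>2$ and $w=\av v^k$,
\[
 \Delta w:=\int B\,(w'+w_*'-w-w_*)\,d\sigma
 \le-c\av v^{k+\gamma}+C\min\{\av v,\av{v_*}\}^{k+\gamma}.
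\]
\end{lemma}
\begin{proof}
Suppose that $\av{v_*}\le\eps\av v$ with $\eps\le1/2$. From
$|v'-v_*|=\cs|v-v_*|$ and $|v_*'-v_*|=\sn|v-v_*|$ we get
$w'+w_*'\le(\cs^k+\sn^k+C\eps)w$. Also $|v-v_*|\ge\av v/2$ and
$\int b(\cs^k+\sn^k-1)\,d\sigma<0$. Hence $\Delta w\le-c\av v^{k+\gamma}$ for a
fixed small $\eps$. The case $\av v\le\eps\av{v_*}$ is symmetric. In the
remaining case $\av v$ and $\av{v_*}$ are comparable, and it suffices to take
$C$ large.
\end{proof}

\begin{lemma}\label{lem:moments}
Let $F$ be as in Theorem~\ref{thm:BE}. In case (b), $\iint\av v^kF\,dvdx$ is
bounded on bounded time intervals. In case (a), if \eqref{eq:lower} holds on an
open interval $J$, then $\iint\av v^sF\,dvdx\in L^1_{\rm loc}(J)$ for every $s$.
\end{lemma}
\begin{proof}
In case (b), $w_n=\min\{\av v^k,n\}$ satisfies
$w_n'+w_{n*}'\le C_k(w_n+w_{n*})$. So
$\frac d{dt}\iint w_nF\le C\Lambda\iint w_nF$, and we let $n\to\infty$.

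In case (a), let $R\ge1$, $\varphi=\min\{|v|^2,R^2\}$, and
\[
 E_R(t)=\iint(|v|^2-R^2)_+F\,dvdx,\qquad
 a_R(t)=\iint_{|v|\ge R}|v|^\gamma F\,dvdx.
\]
Conservation of energy gives $E_R=3-\iint\varphi F$. As $\varphi$ is bounded,
\[
 E_R'=\int_{\{|v_*|\le|v|\}}B\,FF_*\,(\varphi+\varphi_*-\varphi'-\varphi_*')\,d\sigma dv_*dvdx.
\]
The bracket vanishes for $|v|\le R/2$. It is always at most
$\varphi_*\le R^{2-\gamma}|v_*|^\gamma$, because
$\varphi'+\varphi_*'\ge\min\{|v|^2+|v_*|^2,R^2\}\ge\varphi$. Put $C_0=3/\eps_b$. If
$|v|\ge C_0R$, $|v_*|\le1$ and $\cs,\sn\ge\eps_b$, then $|v'|,|v_*'|\ge R$, and
the bracket equals $\varphi_*-R^2$. By \eqref{eq:hyp} and \eqref{eq:lower},
\[
 E_R'\le CR^{2-\gamma}a_{R/2}-cR^2a_{C_0R}\qquad\text{on }J.
\]
Let $t_1<t_2$ lie in $J$, and suppose that $F(t_1)$ has a finite moment of order
$s\ge2$. Then $E_R(t_1)=O(R^{2-s})$, so the bounded function
$A(R)=\int_{t_1}^{t_2}a_R\,dt$ satisfies
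\[
 A(C_0R)\le C'R^{-s}+CR^{-\gamma}A(R/2).
\]
Finitely many iterations give $A(R)=O(R^{-s})$. Hence the moment of order
$s+\gamma/2$ is integrable on $(t_1,t_2)$, and in particular finite at almost
every time there. The lemma follows by induction, starting from $s=2$.
\end{proof}

\end{document}
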